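\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\GC}{\mathcal G}\newcommand{\HC}{\mathcal H}\newcommand{\LC}{\mathcal L}
\newcommand{\MC}{\mathcal M}\newcommand{\BC}{\mathcal B}\newcommand{\NC}{\mathcal N}
\newcommand{\OC}{\mathcal O}\newcommand{\IS}{\mathcal I}
\newcommand{\F}{\mathbb F}\newcommand{\Q}{\mathbb Q}\newcommand{\g}{\mathfrak g}
\newcommand{\CB}{\mathbf C}\newcommand{\ZB}{\mathbf Z}\newcommand{\e}{\epsilon}\newcommand{\la}{\lambda}
\newcommand{\Irr}{\mathrm{Irr}}\newcommand{\supp}{\mathrm{supp}}\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\uni}{\mathrm{uni}}\newcommand{\rk}{\mathrm{rk}}

\begin{document}
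\title{Sharp character bounds at arbitrary elements of finite groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a bound $|\chi(g)|\le f(r)\chi(1)^{\alpha(g)}$ for all irreducible characters and all elements of a finite reductive group of rank $r$, in every characteristic. The exponent is read off from the fixed points of $g$ on nilpotent coadjoint orbits. For classical groups in dimension $n$ we remove the factor $f(r)$ and find the best exponent at every element: it is $1-(1+o(1))\supp(g)/n$ as $n\to\infty$, uniformly in $g$ and in the field. It follows that the random walk given by a class of support $o(n)$ has cutoff at time $n/\supp(g)$.
\end{abstract}
\maketitle

\section{Introduction}

Products of conjugacy classes and random walks on a finite group $G$ are controlled by the ratios $\chi(g)/\chi(1)$, for $\chi\in\Irr(G)$. The most useful estimates for them are exponential, and we put
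\[
\beta(g):=\min\{\beta\ge0 : |\chi(g)|\le\chi(1)^\beta\text{ for all }\chi\in\Irr(G)\}.
\]
For symmetric groups and compact classical groups, the analogous exponent is known asymptotically for large families of elements \cite{OTT,AGKL}.

Let $G=\GC^F$ be a finite reductive group of rank $r$. Bezrukavnikov, Liebeck, Shalev and Tiep \cite[Theorem 1.1]{BLST} proved that
\begin{equation}\label{blst}
|\chi(g)|\le f(r)\chi(1)^{\alpha(\LC)},\qquad \alpha(\LC):=\max_{1\ne u\in\LC\text{ unipotent}}\frac{\dim u^\LC}{\dim u^\GC},
\end{equation}
provided that the characteristic is good and $\CB_G(g)$ lies in a proper split Levi subgroup $\LC$. Taylor and Tiep \cite{TT} allowed non-split $\LC$, under hypotheses that hold when $\ZB(\GC)$ is connected. Unipotent elements, and more generally elements with isolated semisimple part, lie outside the scope of \eqref{blst}. Separate bounds exist for exceptional groups \cite{LiT}.

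For classical groups in dimension $n$, let $\supp(g)$ be the codimension of the largest eigenspace of $g$ on the natural module, taken over an algebraic closure. Guralnick, Larsen and Tiep \cite{GLT1,GLT2} showed that $\beta(g)$ is small when $\log|\CB_G(g)|/\log|G|$ is small. Larsen and Tiep \cite{LT} then proved that $1-\beta(g)\ge c\cdot\supp(g)/n$ for all $g$, with a small absolute constant $c>0$. In this paper we remove the hypotheses on $g$ and on the characteristic from \eqref{blst}, and we show that the correct value of $c$ is $1$.

We now state the results. Throughout, $\GC$ is a connected reductive group over $\overline\F_p$ with $[\GC,\GC]$ simple of rank $r$, $F$ is the Frobenius endomorphism of an $\F_q$-structure, and $G=\GC^F$. The prime $p$ and the centre of $\GC$ are arbitrary. Let $\g=\mathrm{Lie}(\GC)$, and let $\NC\subset\g^*$ be the cone of linear forms that vanish on some Borel subalgebra. It consists of finitely many $\GC$-orbits, in all characteristics (see \cite{Xu}). Writing $\OC^g$ for the fixed points of $g$ on an orbit $\OC$, define
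\[
\alpha(g):=\max\Big\{\frac{\dim\OC^g}{\dim\OC} : \OC\subset\NC\smallsetminus\{0\},\ \OC^g\neq\emptyset\Big\},
\]
with $\alpha(g):=0$ if there is no such orbit.

\begin{thm}\label{main1}
There is a function $f:\mathbb N\to\mathbb N$ such that, for all $G$ as above, all $g\in G$ and all $\chi\in\Irr(G)$,
\[
|\chi(g)|\le f(r)\chi(1)^{\alpha(g)}.
\]
\end{thm}

\begin{rem}
(i) If $g$ is not central then $\alpha(g)<1$. Otherwise the normal closure of $g$, which contains $[\GC,\GC]$, would fix a non-zero point of $\NC$.

(ii) Under the hypotheses of \cite{BLST} or \cite{TT}, the connected centralizer of the semisimple part of $g$ lies in $\LC$. Then $\OC^g\subseteq\OC\cap\mathrm{Lie}(\LC)^*$, which is a finite union of nilpotent $\LC$-orbits. So $\alpha(g)\le\alpha(\LC)$ in good characteristic, and we recover \eqref{blst}. (Those papers take the maximum over $u\in\LC^F$ only. This makes no difference if $F$ fixes every unipotent class of $\LC$.) By \cite[Theorem 1.3]{BLST}, the exponent $\alpha(g)$ is therefore optimal for suitable semisimple elements of $GL_n(q)$.
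\end{rem}

By a \emph{classical group in dimension $n$} we mean one of $SL_n(q)$, $SU_n(q)$, $Sp_n(q)$ and $Spin^\pm_n(q)$, where $n$ is even in the last case if $q$ is even. For these groups we obtain a bound with no multiplicative constant, which is asymptotically optimal at every element.

\begin{thm}\label{main2}
For each $\e>0$ there is $n(\e)$ with the following property. Let $G$ be a classical group in dimension $n\ge n(\e)$ over any finite field, and let $g\in G$. Then
\[
|\chi(g)|\le\chi(1)^{1-(1-\e)\supp(g)/n}\quad\text{for all }\chi\in\Irr(G).
\]
More precisely,
\[
(1-\e)\frac{\supp(g)}{n}\le 1-\beta(g)\le(1+\e)\frac{\supp(g)}{n}.
\]
\end{thm}

The main theorem of \cite{LT} is phrased in terms of class sizes, and we can give its best constant in large rank.

\begin{cor}\label{half}
For each $\e>0$ and every classical group $G$ of sufficiently large dimension,
\[
|\chi(g)|\le\chi(1)^{1-(\frac12-\e)\log|g^G|/\log|G|}
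\]
for all $g\in G$ and $\chi\in\Irr(G)$. The constant $\frac12$ cannot be increased.
\end{cor}

In type $A$ there is also a version without $\e$.

\begin{thm}\label{main3}
There is a function $h:\mathbb N\to\mathbb N$ such that, if $G=SL_n(q)$ or $SU_n(q)$, then
\[
|\chi(g)|\le h(n)\chi(1)^{1-\supp(g)/n}\quad\text{for all }g\in G,\ \chi\in\Irr(G).
\]
\end{thm}

When $\supp(g)\ge2$ this improves on the exponent $(n-2)/(n-1)$ of \cite{TT}. The exponent $1-\supp(g)/n$ was known for the elements of $GL_n(q)$ covered by \cite[Theorem 1.10]{BLST} whose centralizer is a split Levi subgroup, and for characters of low level at elements of small support \cite{GLT1}.

Finally we turn to random walks. Let $P^t$ be the distribution of a product of $t$ independent random conjugates of $g$, and let $U$ be the uniform distribution. Put $\|\phi\|_1=\sum_x|\phi(x)|$ and $\|\phi\|_\infty=|G|\max_x|\phi(x)|$.

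\begin{thm}\label{mix}
Let $\e>0$, let $G$ be a classical group of sufficiently large dimension $n$, and let $g\in G$ be non-central. Put $T=n/\supp(g)$.
\begin{itemize}
\item[(i)] If $t\ge(1+\e)T$, then $\|P^t-U\|_1<\e$. If $t\ge(2+\e)T$, then $\|P^t-U\|_\infty<\e$.
\item[(ii)] If $T>2$ and $t\le(1-\e)T$, then $\|P^t-U\|_1>2-\e$.
\end{itemize}
In particular, the walks with $\supp(g)=o(n)$ have cutoff at time $n/\supp(g)$.
\end{thm}

Hildebrand \cite{Hi} treated transvections in $SL_n(q)$. For general classes the mixing time was known up to a constant factor \cite{LT}.

We do not determine the best exponent for every element in fixed rank. For example, $\alpha(g)>0$ for a regular unipotent element of $GL_n(q)$, although all irreducible characters take the values $0,\pm1$ there. We also do not treat Brauer characters or the Suzuki and Ree groups, and $n(\e)$ is not made explicit.

Theorem \ref{main1} is proved in \S2, by bounding the singular support of character sheaves. In \S3 we combine this with the orthogonality of generalized Green functions to obtain the exponent $1-\supp(g)/n$, up to a factor $q^{O(n^{3/2})}$. That factor is removed in \S4, using tensor powers as in \cite{GLT1,GLT2} and random products as in \cite{LT}.

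\section{Character bounds: Proof of Theorem \ref{main1}}

Fix a Borel subgroup $\BC$ with maximal torus $\mathcal T$ and Weyl group $W$. Put $X=\GC/\BC$ and $N=\dim X$, and let $\mu:T^*X\to\NC$ be the moment map. For $0\le a\le N$, set
\[
\NC_a:=\{\xi\in\NC:\dim\mu^{-1}(\xi)\ge a\}.
\]
This is a closed $\GC$-stable cone. The variety $T^*X\times_\NC T^*X$ is the union of the conormal bundles to the $\GC$-orbits on $X\times X$, so it has dimension $2N$. Hence
\begin{equation}\label{dimN}
\dim\NC_a\le2(N-a).
\end{equation}

\subsection{Singular support}
Sheaves have coefficients in $\overline\Q_\ell$, with $\ell\neq p$. We use the singular support $SS$ of Beilinson \cite{Be} and the characteristic cycle $CC$ of Saito \cite{Sa1}; see \cite{UYZ,Ba} for $\ell$-adic coefficients. On a smooth variety they have the following properties.

\begin{itemize}
\item[(S1)] $SS(K)$ is a closed cone in the cotangent bundle, of pure dimension equal to that of the variety. It commutes with smooth pull-back, and $SS(\pi_*K)\subseteq\pi_\circ SS(K)$ for proper $\pi$, where $\pi_\circ$ is the direct image under the cotangent correspondence. If $K$ is perverse, then $CC(K)$ is effective with support $SS(K)$.
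\item[(S2)] $CC$ is additive, and commutes with smooth pull-back of relative dimension $d$ up to the sign $(-1)^d$. If $j$ is a locally closed immersion and $\mathcal E$ is a rank one local system of order prime to $p$, then $CC(j_!\mathcal E)=CC(j_!\overline\Q_\ell)$ \cite[Theorem 0.1]{SY}.
\item[(S3)] If $\pi:Y\to Y'$ is a morphism of smooth projective varieties and $\dim\pi_\circ SS(K)\le\dim Y'$, then $CC(\pi_*K)=\pi_!CC(K)$ \cite[Theorem 2.2.5]{Sa2}.
\end{itemize}

The first lemma is a qualitative form of a theorem of Massey, which was proved in characteristic $p$ by Sawin \cite{Saw}.

\begin{lem}\label{stalk}
Let $A$ be a perverse sheaf on a smooth irreducible variety $Y$, and let $y\in Y$. If $\HC^{i-\dim Y}(A)_y\ne0$, then $i\le\dim SS(A)_y$.
\end{lem}

\begin{proof}
Put $c=\dim Y-\dim SS(A)_y$. A general $c$-dimensional subspace of $T_y^*Y$ meets $SS(A)_y$ only in $0$. It is the conormal space of a smooth subvariety $j:S\to Y$ through $y$, of codimension $c$, and near $y$ the map $j$ is transversal to $SS(A)$. By \cite[Proposition 8.13]{Sa1}, $j^*A[-c]\cong j^!A[c]$ near $y$, up to a twist. The right hand side lies in ${}^pD^{\le0}$. So the stalk $A_y$ vanishes in degrees greater than $-c$.
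\end{proof}

\subsection{Character sheaves}
We follow \cite{L3}. The results there hold for all $p$, by \cite{L4}. Let $\theta$ be a rank one local system on $\mathcal T$ of order prime to $p$. Its stabilizer in $W$ is $W'_\theta=\Omega\ltimes W_\theta$, where $W_\theta$ is a reflection subgroup. For $w=xw_1$ with $x\in\Omega$ and $w_1\in W_\theta$, let $a(w)$ be the value at $w_1$ of Lusztig's $a$-function on $W_\theta$, and put
\[
C_w:=x\sum_{y\in W_\theta}P_{y,w_1}(1)\,y\in\Q[W],
\]
where the $P_{y,w_1}$ are the Kazhdan--Lusztig polynomials of $W_\theta$. We need two facts from \cite[Chapters 4, 5]{L1}. First, the $C_{w_1}$ with $w_1\in W_\theta$ and $a(w_1)\ge a$ span the two-sided ideal of $\Q[W_\theta]$ that corresponds to the $E\in\Irr(W_\theta)$ with $a(E\otimes\sgn)\ge a$. Second, $E$ does not occur in any symmetric power of the reflection representation of degree less than $a(E)$.

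Let $\IS_w$ be the simple perverse sheaf on $\GC$ extending the local system on $\BC w\BC$ defined by $\theta$. On each $\BC y\BC$ its cohomology sheaves are built from the analogous local system. Up to a global sign, the Euler characteristic of its stalks there is the coefficient of $y$ in $C_w$ \cite[III, \S12]{L3}.

For a complex $\IS$ on $\GC$ that is equivariant for conjugation by $\BC$, define $\Gamma(\IS)$ as follows: pull back along $(g,x)\mapsto x^{-1}gx$, descend to $\GC\times X$, and push forward to $\GC$. Each $\Gamma(\IS_w)$ is a direct sum of shifted character sheaves. We write $\hat\GC_{\theta,a}$ for the set of character sheaves that occur in some $\Gamma(\IS_w)$ with $w\in W'_\theta$ and $a(w)\ge a$. Its size is bounded in terms of $r$ \cite[V, 23.1]{L3}.

Each $F$-stable character sheaf $A$ is normalized to be pure of weight $\dim\GC$. The characteristic functions $\chi_A$ then form an orthonormal basis of the class functions on $G$ \cite[V, \S25]{L3}.

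It is known that character sheaves have nilpotent singular support \cite{MV,Ps}. We need the following refinement. The proof adapts Joseph's method of characteristic polynomials in characteristic $0$ \cite{Jo}, and the operators that appear in it are those of \cite{AM}.

\begin{prop}\label{ss}
If $A\in\hat\GC_{\theta,a}$, then $SS(A)_g\subseteq\NC_a^g$ for all $g\in\GC$.
\end{prop}

\begin{proof}
(i) Let $w\in W'_\theta$ with $a(w)\ge a$. Up to rank one twists, $\IS_w$ is equivariant for left and right translation by $\BC$. By (S1), $SS(\IS_w)$ is therefore the pull-back of a subset $\Lambda\subset T^*X$, which is a union of closures of conormal bundles to Schubert cells. For $y\in W$ let $j_y$ be the inclusion of the cell $\BC y\BC/\BC$, and put $c(y)=CC(j_{y!}\overline\Q_\ell)$. Extend $c$ linearly to $\Q[W]$. By (S1) and (S2), one of $\pm c(C_w)$ is an effective cycle with support $\Lambda$.

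Let $\zeta$ be the hyperplane class on $\mathbb P(T^*X\oplus1)$. It is pulled back from $\mathbb P(\g^*\oplus1)$ along $\mu$. For an $N$-dimensional conical cycle $Z$ on $T^*X$, with closure $\bar Z$, and for $\phi\in CH^j(X)_\Q$, put
\[
\langle Z,\phi\rangle:=\deg(\phi\,\zeta^{N-j}\cap\bar Z).
\]
We extend this linearly in $\phi$.

Let $\tau$ be a simple reflection, and let $\pi:X\to X_\tau$ be the corresponding $\mathbb P^1$-bundle. In the Grothendieck group,
\[
\pi^*\pi_*j_{y!}\overline\Q_\ell=j_{y!}\overline\Q_\ell+j_{y\tau!}\overline\Q_\ell.
\]
Property (S3) applies, because $\pi_\circ$ takes conormal bundles of $\BC$-orbits into conormal bundles of $\BC$-orbits. The map $\pi_!$ is intersection with the divisor $\pi^*T^*X_\tau$, followed by push-forward. The closure of this divisor has class $\zeta-c_1(T_\pi)$. By (S2) and the projection formula,
\[
\langle c(y)+c(y\tau),\phi\rangle=\langle c(y),(c_1(T_\pi)-1)\pi^*\pi_*\phi\rangle.
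\]
Since $c_1(T_\pi)\pi^*\pi_*\phi=\phi-\tau(\phi)$, this gives
\begin{equation}\label{refl}
\langle c(y\tau),\phi\rangle=\langle c(y),-\tau(\phi)-\pi^*\pi_*\phi\rangle.
\end{equation}

(ii) Let $J_j$ be the set of $v\in\Q[W]$ such that $\langle c(v),\phi\rangle=0$ whenever $\deg\phi<j$. As $\pi^*\pi_*$ lowers degrees, \eqref{refl} shows that $J_j$ is a right ideal, and that $J_j/J_{j+1}$ embeds in the dual of $CH^j(X)_\Q\otimes\sgn$. Now $CH^j(X)_\Q$ is a quotient of the $j$th symmetric power of the reflection representation. So $C_{w_1}$ annihilates $J_j/J_{j+1}$ for $j<a$. By complete reducibility it annihilates $\Q[W]/J_a$, and hence $C_w=xC_{w_1}\in J_a$.

Let $S$ be a component of $\Lambda$, put $k=N-\dim\mu(S)$, and let $\phi$ be the $k$th power of an ample class. Every component $S'$ of $\Lambda$ has $\langle S',\phi\rangle\ge0$, as the classes involved are nef. Moreover $\langle S,\phi\rangle>0$, because the general fibre of $S\to\mu(S)$ is a $k$-dimensional subvariety of $X$. Thus $\langle c(C_w),\phi\rangle\ne0$, and so $k\ge a$. It follows that $\mu(\Lambda)\subseteq\NC_a$.

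(iii) We have shown that $SS(\IS_w)\subseteq\GC\times\NC_a$. Since $\NC_a$ is $\GC$-stable, (S1) gives the same inclusion for $\Gamma(\IS_w)$, and hence for its summands. Finally, $A$ is equivariant for conjugation. So $SS(A)_g$ annihilates $(1-\mathrm{Ad}\,g)\g$, which means that it is fixed by $g$.
\end{proof}

\begin{lem}\label{betti}
The total dimension of any stalk of a character sheaf is bounded in terms of $r$.
\end{lem}

\begin{proof}
It suffices to treat $\Gamma(\IS_w)$, and we may assume that $\GC$ is simply connected. Stratify $X$ by the Schubert cell containing $x\BC$ and by the double coset containing $x^{-1}gx$. The stalk at $g$ is built from boundedly many compactly supported cohomology groups of these strata, with coefficients in rank one local systems. Each stratum is defined in an affine space by boundedly many equations and inequations of bounded degree. The local system is a product of $r$ Kummer sheaves, attached to generalized minors of $x^{-1}gx$. By \cite[Theorem 12]{Ka}, the Betti numbers in such a situation are bounded independently of $p$ and of the Kummer characters.
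\end{proof}

Next we pass from character sheaves to characters. When $\ZB(\GC)$ is connected this is Shoji's theorem. The general case is deduced from it by a convolution argument; compare \cite{MV,LY}.

\begin{prop}\label{bridge}
For each $\chi\in\Irr(G)$ there are $\theta$ and $a$ such that the following hold.
\begin{itemize}
\item[(i)] $\chi=\sum c_A\chi_A$, summed over the $F$-stable $A\in\hat\GC_{\theta,a}$, with $|c_A|\le1$.
\item[(ii)] $\chi(1)\ge2^{-O(r^{3/2})}q^{N-a}$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose first that $\ZB(\GC)$ is connected. Then $\chi$ belongs to a family labelled by some $\theta$ and a family $\mathcal F\subseteq\Irr(W_\theta)$. Put $a=a(E\otimes\sgn)$ for $E\in\mathcal F$. By \cite{Sh}, together with \cite{L4} for small $p$, the character $\chi$ is a combination of the $\chi_A$ with $A$ in the family of character sheaves with the same label. Such an $A$ has non-zero multiplicity in Lusztig's virtual complex $R_E$ for some $E\in\mathcal F$ \cite[III, \S16]{L3}. Up to a scalar, $R_E$ is the image of the central idempotent of $E$ under the linear map that sends $C_w$ to $\pm[\Gamma(\IS_w)]$. This idempotent lies in the span of the $C_w$ with $a(w)\ge a$. Hence $A\in\hat\GC_{\theta,a}$.

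By \cite[4.26, 5.27]{L1}, $\chi(1)=D(q)/n_\chi$. Here $n_\chi\le2^{O(r)}$, and $D$ is a monic polynomial of degree $N-a$ that divides the order polynomial of $[\GC,\GC]^F$. That polynomial has $O(r^{3/2})$ cyclotomic factors $\Phi$, and each satisfies $\Phi(q)\ge q^{\deg\Phi}/4$. This gives (ii).

In general, take a regular embedding $\GC\to\tilde\GC$ and $\tilde\chi\in\Irr(\tilde\GC^F)$ lying above $\chi$. Then $\tilde\chi(1)/\chi(1)\le r+1$, which gives (ii). The complexes $\Gamma(\IS_w)$ for $\tilde\GC$ restrict to those for $\GC$, up to shift. So $\tilde\chi|_G$ lies in the span $I$ of the $\chi_A$ with $A\in\hat\GC_{\theta,a}$. We claim that $I$ is an ideal of the convolution algebra of class functions. Granting this, $\chi\in I$, and $|c_A|\le1$ by orthonormality.

To prove the claim, let $K$ be any character sheaf and let $a(w)\ge a$. It suffices to show that the perverse composition factors of $K*\Gamma(\IS_w)\cong\Gamma(K*\IS_w)$ lie in $\hat\GC_{\theta,a}$, where $*$ is convolution with compact supports. Up to shift, $\IS_w$ is a summand of $\IS_1*\IS_w$. The complex $K*\IS_1$ is equivariant for conjugation by $\BC$, and is $(\BC,\theta)$-equivariant for right translation. So its composition factors are of the form $\IS_x$ with $x\in W'_\theta$. The composition factors of $\IS_x*\IS_w$ are of the form $\IS_y$, with $y$ below $w$ in the Kazhdan--Lusztig preorder of $W'_\theta$ (see \cite{LY}). These satisfy $a(y)\ge a(w)$, and the claim follows.
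\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $\theta$ and $a$ as in Proposition \ref{bridge}, and let $A\in\hat\GC_{\theta,a}$ be $F$-stable. The eigenvalues of $F$ on $\HC^{i-\dim\GC}(A)_g$ have absolute value at most $q^{i/2}$. If this space is non-zero, then Lemma \ref{stalk}, Proposition \ref{ss} and \eqref{dimN} give
\[
i\le\dim\NC_a^g=\max_{\OC\subseteq\NC_a}\dim\OC^g\le2\alpha(g)(N-a).
\]
By Lemma \ref{betti}, $|\chi_A(g)|\le f_1(r)q^{\alpha(g)(N-a)}$ for some function $f_1$. Now sum over $A$ and apply Proposition \ref{bridge}.
\end{proof}

\section{Classical groups: Proof of Theorem \ref{main3}}

In this section $\GC$ is $SL_n$, $Sp_n$, $Spin_n$ with $p$ odd, or $SO_n$ with $p=2$ and $n$ even. In the orthogonal cases we assume $n\ge9$. Centralizers of semisimple elements of $\GC$ are connected. Implied constants are absolute. We shall use the bound $k(G)\le27.2q^r$ for the class number \cite{FG}.

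\begin{prop}\label{base}
Let $g\in G$, $m=n-\supp(g)$ and $\chi\in\Irr(G)$. Then
\[
|\chi(g)|\le q^{O(n^{3/2})}\chi(1)^{m/n}.
\]
If $\GC=SL_n$, the first factor may be replaced by a function of $n$ alone.
\end{prop}

The last assertion is Theorem \ref{main3}. Let $g=su$ be the Jordan decomposition, and put $\HC=\CB_\GC(s)$ and $H=\HC^F$. Take $\theta$ and $a$ from Proposition \ref{bridge}, and fix an $F$-stable $A\in\hat\GC_{\theta,a}$.

\subsection{Generalized Green functions}
The simple equivariant perverse sheaves on the unipotent variety $\HC_\uni$ fall into blocks \cite{L2}. A block is attached to a Levi subgroup $\LC$ of $\HC$ and a cuspidal local system on a distinguished unipotent class $C_0$ of $\LC$. Its members $IC_E$ are indexed by the $E\in\Irr(W_\LC)$, where $W_\LC=\mathbf N_\HC(\LC)/\LC$. We write $\overline{C_E}$ for the support of $IC_E$, and put $Y=X(\ZB(\LC)^\circ)\otimes\mathbb R$ and $z=\dim Y$. We need the following facts.

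\begin{itemize}
\item[(G1)] For a Levi subgroup $\MC\supseteq\LC$, parabolic restriction of $IC_E$ to $\MC$ corresponds to restriction of $E$ to $\mathbf N_\MC(\LC)/\LC$. The sign character corresponds to the class containing $C_0$, and the trivial character to the class induced from $C_0$ \cite[\S\S8, 9]{L2}.
\item[(G2)] The characteristic functions $X_E$ of the $F$-stable $IC_E$ with $C_E$ inside a closed $F$-stable set form a basis of the class functions of $H$ supported on that set. Different blocks are orthogonal. Let $F$ act on $Y$ as $q\phi$. For suitable normalizations, and extensions $\tilde E$ of $E$ to $W_\LC\langle\phi\rangle$,
\[
[X_E,X_{E'}]_H=\frac1{|W_\LC|}\sum_{w\in W_\LC}\frac{\tilde E(w\phi)\overline{\tilde E'(w\phi)}}{\det(q-w\phi\mid Y)};
\]
see \cite[II, \S\S9, 10; V, \S24]{L3}.
\item[(G3)] The restriction of $A$ to $s\HC_\uni$ is a direct sum of complexes $IC_E[\dim\GC-\dim\HC+z]$, where $z$ is the same for all the blocks that occur. This holds for every semisimple $s\in\GC$ \cite[II, \S8]{L3}.
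\end{itemize}

Call a pair $(E,E')$ in a common block \emph{relevant} if $IC_E$ occurs in $A|_{s\HC_\uni}$ and $C_{E'}\subseteq\overline{u^\HC}$. Let $\delta(E,E')$ be the least $j$ such that $E'$ occurs in $E\otimes S^jY$.

\begin{lem}\label{orth}
We have
\[
|\chi_A(g)|\le R\cdot\max q^{\frac12(\dim\CB_\GC(g)-z)-\delta(E,E')},
\]
where the maximum is over relevant pairs, and is $0$ if there are none. The factor $R$ is at most $q^{O(n\log n)}$, and is also bounded by a function of $n$.
\end{lem}

\begin{proof}
Define class functions on $H$, supported on unipotent elements, by $\varphi(v)=\chi_A(sv)$ and $\psi=|\CB_G(g)|^{1/2}1_{u^H}$. Then $\|\varphi\|\le1$, $\|\psi\|=1$, and
\[
\chi_A(g)=|\CB_G(g)|^{1/2}[\varphi,\psi]_H.
\]
Write $\varphi=\sum x_EX_E$ and $\psi=\sum y_{E'}X_{E'}$. By (G2), only relevant pairs contribute to $[\varphi,\psi]_H$.

The $\tilde E$ are orthonormal on the coset $W_\LC\phi$. So the Gram matrix of the $X_E$ in a block has all eigenvalues at least $(q+1)^{-z}$. It follows that
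\[
|x_E|\le(q+1)^{z/2}\|\varphi\|,\qquad|y_{E'}|\le(q+1)^{z/2}.
\]
Next expand $\det(q-w\phi)^{-1}=q^{-z}\sum_jq^{-j}\mathrm{tr}(w\phi\mid S^jY)$ in (G2). The $j$th average over $W_\LC$ vanishes for $j<\delta:=\delta(E,E')$. By the Cauchy--Schwarz inequality it is always at most $\dim S^jY$ in absolute value. Hence
\[
|[X_E,X_{E'}]_H|\le q^{-z}\sum_{j\ge\delta}\binom{j+z}{z}q^{-j}\le2^{z+1}\binom{\delta+z}{z}q^{-z-\delta}.
\]
Here $z\le n$, and $\delta\le n^2$ because the coinvariant algebra affords the regular representation. At most $k(G)^2$ pairs contribute, and $|\CB_G(g)|\le2^{O(n)}q^{\dim\CB_\GC(g)}$. This gives the bound with $R\le q^{O(n\log n)}$.

For the other bound on $R$, note that the number of unipotent classes of $H$ is bounded in terms of $n$. By (G3) and Lemma \ref{betti}, $|\varphi(v)|^2$ is at most $q^{\dim\CB_\HC(v)-z}$ times a function of $n$. So $q^{z/2}\|\varphi\|$, and with it $|x_E|$, is bounded in terms of $n$.
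\end{proof}

\subsection{The relative Weyl groups}
Let $V_\la$ be the eigenspaces of $s$ on the natural module. Up to isogeny and central tori, $\HC$ is a product of the following factors:
\begin{itemize}
\item groups $GL(V_\la)$, where outside type $A$ the eigenvalues $\la\neq\la^{-1}$ share one factor;
\item outside type $A$, the symplectic or orthogonal groups on $V_{\pm1}$.
\end{itemize}
Put $e_\la=1$ in the first case and $e_\la=2$ in the second.

The blocks are listed in \cite[\S\S10--14]{L2} and \cite{LSp}. In each factor, $\LC$ has the form $GL_d^k$ if $e=1$, and $GL_d^k\times Cl_t$ if $e=2$, where $Cl_t$ is a semisimple symplectic or orthogonal group, possibly trivial. Thus $\dim V_\la=e_\la d_\la k_\la+t_\la$, with $t_\la=0$ if $e_\la=1$. The corresponding factor of $W_\LC$ is $S_k$ if $e=1$, and of type $B_k$ or $D_k$ if $e=2$, with its usual action. The class $C_0$ is regular in each $GL_d$. Being distinguished, it has at most $2\sqrt n$ Jordan blocks in $Cl_t$ \cite{LS}.

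We write $\pi^*$ for the dual of a partition $\pi$. Put $W(j)=S_j$ if $e=1$, and $W(j)=W(D_j)$ if $e=2$. This group has $\frac e2(j^2-j)$ reflections. An irreducible character of a factor of $W_\LC$ is labelled by a partition or a bipartition; in type $D$ we take a bipartition lying above it. Let $\rho$ be the partition of $k$ formed by all the row lengths of the label, and $\gamma$ the one formed by all the column lengths. The usual construction by induction shows that the character contains
\begin{equation}\label{young}
\begin{array}{ll}
1\text{ on }\prod_jW(\rho_j),&\quad\sgn\text{ on }\prod_lS_{\rho^*_l},\\[3pt]
\sgn\text{ on }\prod_iW(\gamma_i),&\quad1\text{ on }\prod_lS_{\gamma^*_l}.
\end{array}
\end{equation}
In type $D$ these subgroups are taken up to conjugation in $W(B_k)$.

Fix a relevant pair $(E,E')$. Let $\rho_\la$ be the row partitions of the factors of $E$, and let $\gamma_\la$ be the column partitions of the factors of $E'$.

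Let $\MC$ be the Levi subgroup of $\HC$ that corresponds to $\prod S_{\rho^*_{\la,l}}$. Up to isogeny and central tori, it is $\prod GL_{dj}\times\MC_0$. Here $(d,j)$ runs over the pairs $(d_\la,\rho^*_{\la,l})$, and $\MC_0$ is the product of the groups $Cl_t$. Let $\xi\in\mathrm{Lie}(\MC)^*\subseteq\g^*$ be regular nilpotent on each $GL_{dj}$, and zero on $\MC_0$.

\begin{lem}\label{wave}
We have $\xi\in\NC_a$.
\end{lem}

\begin{proof}
Write $\MC=\CB_\HC(\omega)$ for a cocharacter $\omega$. Let $\MC_1=\CB_\GC(\omega)$, and let $\mathcal U$ be the unipotent radical of the parabolic subgroup defined by $\omega$. Choose $s'=s\omega(t)$ with $\CB_\GC(s')=\MC$; all but finitely many $t$ will do. The parabolic restriction $B$ of $A$ to $\MC_1$ is a sum of character sheaves \cite[I, 6.9]{L3}. So it is isomorphic to its translate by $\omega(t)$.

Let $x\in\MC_1$ be semisimple, and let $v\in\CB_{\MC_1}(x)$ be unipotent. Conjugation defines a map $\mathcal U\times xv\CB_{\mathcal U}(x)\to xv\mathcal U$, which is a $\CB_{\mathcal U}(x)$-torsor. So, up to shift, $B|_{x\CB_{\MC_1}(x)_\uni}$ is the parabolic restriction of $A|_{x\CB_\GC(x)_\uni}$. Taking $x=s$ and $x=s'$, we see that $A|_{s'\MC_\uni}$ is, up to shift, the parabolic restriction of $A|_{s\HC_\uni}$ to $\MC$. By (G1) and \eqref{young}, it contains $IC_\sgn$.

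Let $u_0\in C_0$. By (G3), the stalk of $A$ at $s'u_0$ is non-zero in degree $\dim\CB_\MC(u_0)-z-\dim\GC$. Lemma \ref{stalk} and Proposition \ref{ss} now give
\begin{equation}\label{big}
\dim\NC_a^{s'u_0}\ge\dim\CB_\MC(u_0)-z=\sum(dj^2-j)+\dim\CB_{\MC_0}(u_0).
\end{equation}

The set $\NC^{s'}$ lies in the nilpotent cone of $\MC$. In type $A$, or for odd $p$, this is clear from nilpotent matrices. In the other cases $\MC$ is a Levi subgroup of $\GC$, and we can use Borel's fixed point theorem. Hence $\NC_a^{s'u_0}$ is a closed subset of $\prod Z_{d,j}\times Z_0$, the product of the fixed loci of $u_0$ on the nilpotent cones of the factors of $\MC$.

In $GL_{dj}$, the element $u_0$ has $j$ Jordan blocks of size $d$. So $Z_{d,j}$ is the set of nilpotent $j\times j$ matrices over $\overline\F_p[T]/(T^d)$, which is irreducible of dimension $dj^2-j$. It contains a regular nilpotent element $x$ of $\mathfrak{gl}_{dj}$, since $1+x^j$ is conjugate to $u_0$.

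As $\MC_0$ has finitely many nilpotent orbits, the variety of pairs consisting of an element of $\MC_0$ and a nilpotent form fixed by it has dimension $\dim\MC_0$. Hence $\dim Z_0\le\dim\CB_{\MC_0}(u_0)$. By \eqref{big}, $\NC_a$ therefore contains $\prod Z_{d,j}\times Z_0'$ for some irreducible component $Z_0'$ of $Z_0$. This component is a closed cone, so it contains $0$, and the lemma follows.
\end{proof}

Put $\kappa=\frac12$ if $\GC=SL_n$, and $\kappa=\frac14$ otherwise. Let $\nu$ be the dual of the partition of $n$ formed by the numbers $d_\la\rho^*_{\la,l}$, each taken $e_\la$ times, together with $\sum t_\la$ parts equal to $1$. Here and below $\la$ runs over all eigenvalues of $s$, and $\la$, $\la^{-1}$ carry the same data if they share a factor. We claim that
\begin{equation}\label{orbit}
N-a\ge\tfrac12\dim(\GC\cdot\xi)\ge\kappa\Big(n^2-\sum_j\nu_j^2\Big)-O(n),
\end{equation}
with no error term for $SL_n$.

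The first inequality follows from Lemma \ref{wave} and \eqref{dimN}. In type $A$, or for odd $p$, the second is the usual formula for a nilpotent orbit of Jordan type $\nu^*$. In the remaining cases, view $\xi$ as a matrix in the Levi subalgebra $\mathfrak{gl}_{n/2}$. Its centralizer there has dimension $c=\frac14\sum\nu_j^2$. In each of the two opposite nilradicals, the stabilizer of $\xi$ consists of symmetric matrices $M$ with $\xi M=M\,{}^t\xi$, or the transposed condition. Such matrices form a space of dimension at most $(c+n/2)/2$. So the stabilizer of $\xi$ in $\g$ has dimension at most $2c+n/2$, which proves \eqref{orbit}.

\begin{lem}\label{table}
For every relevant pair,
\[
\tfrac12(\dim\CB_\GC(g)-z)-\delta(E,E')\le\frac mn(N-a)+O(n^{3/2}).
\]
For $SL_n$ there is no error term.
\end{lem}

\begin{proof}
(i) Put $\delta=\delta(E,E')$. By \eqref{young} and Mackey's formula, $S^\delta Y$ contains the sign character of the intersection of $\prod W(\gamma_{\la,i})$ with a conjugate of $\prod W(\rho_{\la,j})$. This intersection contains $\prod W(b_{\la,ij})$, for some non-negative integer matrices $b_\la$ with row sums $\gamma_{\la,i}$ and column sums $\rho_{\la,j}$. A polynomial that is anti-invariant under a reflection group is divisible by the product of its positive roots. Hence
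\begin{equation}\label{delta}
\delta\ge\kappa\sum_{\la,i,j}(e_\la b_{\la,ij})^2-\kappa\sum_\la e_\la^2k_\la.
\end{equation}
The last term is $O(n)$, and for $SL_n$ it equals $(z+1)/2$.

(ii) Let $\mu_{\la,i}$ be the number of Jordan blocks of $u$ on $V_\la$ of size at least $i$. Then $\max\mu_{\la,i}=m$. By \cite[Theorems 3.1, 4.2]{LS},
\begin{equation}\label{cent}
\dim\CB_\GC(g)\le2\kappa\sum_{\la,i}\mu_{\la,i}^2+O(n),
\end{equation}
and $\dim\CB_\GC(g)=\sum\mu_{\la,i}^2-1$ for $SL_n$.

Apply (G1) to $E'$ and the Levi subgroup that corresponds to $\prod S_{\gamma^*_{\la,l}}$. By \eqref{young}, the parabolic restriction of $IC_{E'}$ is non-zero at an element $v$ that is regular in each factor $GL_{d_\la\gamma^*_{\la,l}}$ and agrees with $u_0$ in each $Cl_t$. So $\overline{C_{E'}}$ meets the coset of the unipotent radical through $v$. Contracting that radical, we get $v\in\overline{C_{E'}}\subseteq\overline{u^\HC}$. Thus the dual Jordan partition of $v$ on $V_\la$ dominates $\mu_\la$.

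(iii) We now modify each matrix $b_\la$ in three steps.
\begin{itemize}
\item Replace each entry $b$ by a $d_\la\times d_\la$ block with all entries equal to $e_\la b/d_\la$. The sum of the squares of the entries is then $\sum_{i,j}(e_\la b_{\la,ij})^2$.
\item If $t_\la>0$, add the dual Jordan partition of $u_0\in Cl_{t_\la}$ to the first column, padding with zero rows if necessary. Its parts are at most $2\sqrt n$, so the sum of squares grows by $O(n^{3/2})$. The row sums now form the dual Jordan partition of $v$ on $V_\la$.
\item By (ii) and the Hardy--Littlewood--P\'olya theorem, we may multiply on the left by a doubly stochastic matrix so that the row sums become $\mu_\la$. This keeps the column sums, and does not increase the sum of squares.
\end{itemize}
Stack the resulting matrices one above another, and discard zero rows. We obtain a non-negative matrix $(B_{ij})$ whose row sums $\mu_i$ are the $\mu_{\la,i}$, and whose column sums are the $\nu_j$. At most two eigenvalues have $t_\la>0$. So \eqref{delta} and \eqref{cent} give
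\[
\tfrac12(\dim\CB_\GC(g)-z)-\delta\le\kappa\sum_i\Big(\mu_i^2-\sum_jB_{ij}^2\Big)+O(n^{3/2}),
\]
with no error term for $SL_n$.

(iv) We finish as in the proof of \cite[Theorem 1.10]{BLST}. By the Cauchy--Schwarz inequality, $\nu_j^2\le n\sum_iB_{ij}^2/\mu_i$. Hence
\[
n^2-\sum_j\nu_j^2\ge n\sum_i\frac{\mu_i^2-\sum_jB_{ij}^2}{\mu_i}\ge\frac nm\sum_i\Big(\mu_i^2-\sum_jB_{ij}^2\Big).
\]
The lemma now follows from \eqref{orbit}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{base}]
The number of terms in Proposition \ref{bridge}(i) is at most $k(G)$, and is also bounded in terms of $n$. Apply Lemmas \ref{orth} and \ref{table} to each term, and then use Proposition \ref{bridge}(ii).
\end{proof}

\section{Uniform bounds: Proof of Theorem \ref{main2}}

Let $G$ be a classical group with natural module $V=\F_Q^n$, where $Q=q^2$ for unitary groups and $Q=q$ otherwise. Recall that $\log_q|G|$ has order of magnitude $n^2$, and that the least degree of a non-trivial character of $G$ tends to infinity with $n$.

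\subsection{Characters of small degree}
We use the main theorem of \cite{GLT2}: for each $\eta>0$ there is $\delta>0$ such that $|\CB_G(x)|\le|G|^\delta$ implies $\beta(x)\le\eta$.

\begin{prop}\label{additive}
Let $\eta>0$. If $n$ is large enough, then $\beta(g)\le1-\supp(g)/n+4\eta$ for all $g\in G$.
\end{prop}

\begin{proof}
Take $\delta$ as above, and put $b=1-\supp(g)/n$. Let $\chi(1)>1$, and let $k$ be minimal with $\chi(1)^k\ge|G|^{\delta/4}$. For large $n$, the factor $q^{O(n^{3/2})}$ in Proposition \ref{base} is at most $\chi(1)^{k\eta}$. This settles the case $k=1$.

If $k>1$, then $\chi(1)^{2k}\le|G|^\delta$. Write $\chi^k=\sum_\psi m_\psi\psi$ with $\psi\in\Irr(G)$. Separating the classes with $|\CB_G(x)|\le|G|^\delta$ from the others, we get for large $n$
\[
M:=\sum m_\psi\le[\chi^k,\chi^k]_G\le\chi(1)^{2k\eta}+k(G)\le\chi(1)^{3k\eta}.
\]
By Proposition \ref{base} and H\"older's inequality,
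\[
|\chi(g)|^k\le\chi(1)^{k\eta}\sum m_\psi\psi(1)^b\le\chi(1)^{k\eta}M^{1-b}\chi(1)^{kb}\le\chi(1)^{k(b+4\eta)}.\qedhere
\]
\end{proof}

\subsection{Elements of small support}
Fix $0<\eta<\frac1{10}$. We show that $1-\beta(g)\ge(1-8\eta)\sigma/n$ for large $n$, where $\sigma=\supp(g)$. By Proposition \ref{additive} we may assume that
\begin{equation}\label{eta}
\beta(x)\le1-\supp(x)/n+\eta^2\quad\text{for all }x\in G.
\end{equation}
This suffices if $\sigma\ge\eta n$, so let $0<\sigma<\eta n$. The largest eigenspace of $g$ is then unique, and its eigenvalue $\la$ lies in $\F_Q$.

Put $k=\lfloor\eta n/\sigma\rfloor$, so that $k\sigma\ge\eta n/2$. Let $g_1,\dots,g_k$ be independent random conjugates of $g$. Define operators on $V$ by $h_j=\la^{-j}g_1\cdots g_j$, and set
\[
R_j=\rk(h_j-1),\qquad D_j=R_{j-1}+\sigma-R_j.
\]
Then $R_j\le\eta n$, and $\supp(g_1\cdots g_k)=R_k$.

We have $R_j=\rk(y-y')$, where $y=\la^{-1}g_j-1$ and $y'=h_{j-1}^{-1}-1$. By the standard inequality for the rank of a sum, $D_j\le t_1+t_2$. Here $t_1$ is the dimension of the intersection of the images of $y$ and $y'$ in $V$, and $t_2$ is the same quantity for their transposes in $V^*$.

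For $1\le t\le\eta n$, the $G$-orbit of a linearly independent $t$-tuple in $V$ or $V^*$ has size at least $\frac14Q^{tn-t(t+1)/2}$ \cite[\S2]{LT}. Each of the images contains at most $Q^{t\eta n}$ tuples. So, conditionally on $h_{j-1}$,
\[
\mathrm{Prob}(t_i\ge t)\le4Q^{2t\eta n-tn+t(t+1)/2}\le4Q^{-(1-3\eta)tn}\qquad(i=1,2).
\]

Let $\chi(1)>1$, and put $\vartheta=1-4\eta$. Since $\chi(1)\le Q^{n^2/2}$ and $D_j\le2\max(t_1,t_2)$, we have for large $n$
\[
\mathbb E\big(\chi(1)^{\vartheta D_j/n}\mid h_{j-1}\big)\le1+8\sum_{t\ge1}Q^{-\eta tn}\le1+\frac1n.
\]
Now $R_k=k\sigma-\sum D_j$ and $k\le n$. Hence $\mathbb E\,\chi(1)^{-\vartheta R_k/n}\le3\chi(1)^{-\vartheta k\sigma/n}$.

The expectation of $\chi(g_1\cdots g_k)/\chi(1)$ is $(\chi(g)/\chi(1))^k$. By \eqref{eta}, and since $3\le\chi(1)^{\eta^2}$ for large $n$,
\[
\Big|\frac{\chi(g)}{\chi(1)}\Big|^k\le\chi(1)^{\eta^2}\,\mathbb E\,\chi(1)^{-\vartheta R_k/n}\le\chi(1)^{2\eta^2-\vartheta k\sigma/n}\le\chi(1)^{-(1-8\eta)k\sigma/n}.
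\]
This proves the character bound in Theorem \ref{main2}.

\subsection{Optimality}
Let $\beta=\beta(g)$ and $m=n-\supp(g)$. We show that, for large $n$,
\begin{equation}\label{opt}
1-\beta\le\frac{\supp(g)}{n-11\sqrt n}.
\end{equation}
This is trivial if $m<\sqrt n$. Otherwise, let $\la$ be an eigenvalue of $g$ whose eigenspace has dimension $m$. Its degree $d$ over $\F_Q$ is at most $n/m\le\sqrt n$.

The group $G\times\F_{Q^d}^\times$ permutes $V\otimes\F_{Q^d}$, and the element $(g,\la^{-1})$ has $Q^{dm}$ fixed points. Let $\sum m_\chi\chi$ be the permutation character of $G$ on this set. Then $M:=\sum m_\chi$ is at most the number of $G$-orbits on $V^{2d}$.

By Witt's lemma, the orbit of a $2d$-tuple under the full linear or isometry group is determined by its linear relations and the values of the form. There are at most $Q^{8d^2}$ choices for these data. The image of $G$ has index at most $4Q$ in that group, so $M\le Q^{11d^2}$. By H\"older's inequality,
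\[
Q^{dm}\le\sum m_\chi|\chi(g)|\le M^{1-\beta}Q^{dn\beta}\le Q^{11d^2(1-\beta)+dn\beta}.
\]
Thus $(1-\beta)(n-11d)\le n-m$. This gives \eqref{opt}, and completes the proof of Theorem \ref{main2}.\qed

\begin{proof}[Proof of Corollary \ref{half}]
It suffices to show that $\log|g^G|/\log|G|\le(2+o(1))\sigma/n$, where $\sigma=\supp(g)\geq1$. This is clear if $\sigma\ge n/2$. Otherwise $g-\la$ has rank $\sigma$ for some $\la\in\F_Q$. For $SL_n(q)$, counting matrices of rank $\sigma$ gives $|g^G|\le4q^{2\sigma n}$, while $\log_q|G|\sim n^2$. In the other cases, the kernel of $g-\la$ is the orthogonal space of its image. So $|g^G|\le8Q^{\sigma n}$, while $\log_Q|G|\sim n^2/2$.

For a transvection in $SL_n(q)$ we have $\log|g^G|/\log|G|\sim2/n$, and $1-\beta(g)\sim1/n$ by Theorem \ref{main2}. So the constant $\frac12$ is optimal.
\end{proof}

\section{Random walks}

\begin{proof}[Proof of Theorem \ref{mix}]
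(i) By Fourier inversion and the upper bound lemma of \cite{DS},
\[
\|P^t-U\|_1^2\le\sum_{\chi\ne1}\chi(1)^2\Big|\frac{\chi(g)}{\chi(1)}\Big|^{2t},\qquad\|P^t-U\|_\infty\le\sum_{\chi\ne1}\chi(1)^2\Big|\frac{\chi(g)}{\chi(1)}\Big|^{t}.
\]
For large $n$, and $t$ in the respective ranges, Theorem \ref{main2} bounds each sum by $\sum_{\chi\ne1}\chi(1)^{-\e/2}$. This tends to $0$ as $n\to\infty$, uniformly in $q$, by \cite[Theorem 1.2]{LiSh}.

(ii) As $T>2$, the eigenvalue $\la$ of $g$ on its largest eigenspace lies in $\F_Q$. If $t\le(1-\e)T$, then $P^t$ is supported on the set of $x\in G$ with $\dim\ker(x-\la^t)\ge\e n$. The average of $|\ker(x-\la^t)|$ over $G$ is at most the number of $G$-orbits on $V$, which is at most $Q^{11}$. By Markov's inequality, this set has uniform measure at most $Q^{11-\e n}$. Hence $\|P^t-U\|_1\ge2-2Q^{11-\e n}$, as required.
\end{proof}

\end{document}
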